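\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hol}{\mathrm{hol}}
\begin{document}

\begin{center}
\textbf{THE UNIQUENESS PROBLEM FOR TANGENT SECTIONS\\
AND POINT X-RAYS OF CONVEX BODIES}\\
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}ABSTRACT\end{center}
Barker and Larman asked whether a convex body containing a sphere in
its interior is determined by the volumes of its sections by the
hyperplanes tangent to that sphere. We show that the answer is
negative in dimensions two and four. We also show that directed
X-rays from two point sources never suffice to determine all convex
bodies, so that Vol\v{c}i\v{c}'s three-point solution of Hammer's
X-ray problem is optimal. In each case uncountably many bodies share
the same data.
\vspace{.6cm}

\textbf{0. Introduction.}

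Twenty-five years ago, \cite{BL} raised the following question. Two
convex bodies in $\mathbb R^n$ contain the unit ball in their
interiors, and every hyperplane tangent to the unit sphere cuts them
in sections of equal $(n-1)$-volume. Must the bodies coincide? In the
plane, that paper gives a positive answer when the chords have
constant length. The answer is also positive for polygons \cite{XMC}
and for polytopes in any dimension \cite{Yaskin}. Uniqueness theorems
using two inner bodies are proved in \cite{YZ}, where the question is
also posed for the volumes of caps. A first-order result for bodies
close to the inner one is given in \cite{MM}. To our knowledge the
question has remained open in every dimension $n\geq2$.

An older problem of the same kind is that of \cite{Hammer} (see
\cite{CFG}, Problem A2): how many X-ray pictures, taken from point
sources, are needed to determine a planar convex body? The
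\emph{directed X-ray} at a point records the length of the
intersection of the body with each ray issuing from that point.
\cite{Falconer} and \cite{Gardner83} showed that two sources suffice
when the line joining them meets the interior of the body.
\cite{Volcic} showed that three non-collinear sources always suffice.
This left open whether two sources suffice when the line joining them
misses the body (see \cite{Gardner}, Chapter 5).

We answer both questions in the negative. The first result is the
following (Propositions 5.1 and 5.5). \emph{Let $n=2$ or $n=4$, let
$R>1$, and let $k\geq2$ be an integer. Every $C^k$ neighborhood of the
ball of radius $R$ about the origin contains an uncountable family of
convex bodies, such that each hyperplane tangent to the unit sphere
cuts all of them in sections of the same volume.} In the plane, the
same holds for the areas of caps (Proposition 5.4).

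For Hammer's problem we prove (Proposition 5.2): \emph{given any two
points of the plane, there are uncountably many convex bodies, with
$C^k$ boundaries of positive curvature, which have the same directed
X-rays at both points.} The least number of sources whose directed
X-rays determine all planar convex bodies is therefore exactly three.
Non-uniqueness for two sources extends to all dimensions
(Corollary 5.3).

The method has a parallel in \cite{Freire}, a study of Steiner networks in
convex domains. There a hexagonal cell is sought by successive
projection around a closed configuration of lines, and the failure of
the chain to close is measured by a `holonomy'. Counterexamples are
found near degenerate curves, which carry a whole one-parameter family
of closed configurations, by adding a perturbation whose defect is
prescribed. The situation here is similar. Our degenerate curves carry a
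one-parameter family of inscribed polygons, whose sides are among the
lines being measured (\emph{Section 1}). Along each arc of vertices we
place a thin `lune', and project the mass of each lune onto the next.
If this chain closes, the measured lines cannot distinguish the even
lunes from the odd ones.

The difficulty is that our holonomy is a function which must vanish
identically. A perturbation of one arc makes it smaller than any given
power of the thickness of the lunes (\emph{Section 2}). To remove the
remainder, we move it along the zigzag paths inside two adjacent
lunes. Going out along one zigzag and returning along the other
stretches it, and this gives a contraction (\emph{Section 3}). A fixed
point argument then closes the chain (\emph{Section 4}), and the
examples follow (\emph{Section 5}).

Other ingredients also have precedents. Switching alternate pieces
around a polygon is the classical source of non-uniqueness for
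parallel X-rays \cite{GM}, where symmetry closes the chain. Measures
adapted to the lines, like those of Section 5, are the standard tool
in the uniqueness proofs of \cite{Volcic} and \cite{YZ}. Stretching a
function and then rolling it up is a device of \cite{Mather}, and a
similar contraction is used in \cite{BT} to restore broken
separatrices. The simple form taken by sections of bodies of
revolution in $\mathbb R^4$ was exploited in \cite{NRZ}.

We do not settle the Barker--Larman question in dimensions other than
two and four. There the corresponding equations for bodies of
revolution have non-local terms. The proof gives any finite degree of
smoothness, but does not give $C^\infty$ examples.
\vspace{.4cm}

\textbf{1. Polygons in strictly convex curves.}

\emph{1.1 Generalities.} An integer $k\geq 2$ is fixed throughout. Let
$\cal C$ be a closed convex $C^\infty$ curve of positive curvature. A
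\emph{band} of order $N\geq3$ consists of smooth embeddings
$B_1,\dots,B_N$ of an open interval $I$ into $\cal C$, with disjoint
images. Indices are taken mod $N$, and $\ell_j(u)$ is the line through
$B_j(u)$ and $B_{j+1}(u)$. Different pairs $(j,u)$ give different
lines.

At $B_j(u)$ the lines $\ell_{j-1}(u)$ and $\ell_j(u)$ are transversal
to each other and to $\cal C$, and $B_j'(u)\neq0$. Hence
$$(u,u')\longmapsto \ell_{j-1}(u)\cap\ell_j(u')$$
defines coordinates near the arc $B_j(I)$, in which $\cal C$ is the
diagonal $u=u'$. We fix a measure $\nu$ with smooth positive density
near these arcs, and write $d\nu=W_j(u,u')\,du\,du'$ in the $j$th
chart.

Let $I_0\subset I$ be a compact interval. A \emph{lune} over $I_0$ is
a set given in the $j$th chart by
$$\Lambda_j=\{(u,u'):\ u\in I_0,\ g_j(u)\leq u'\leq f_j(u)\}.$$
Here $f_j,g_j$ are $C^k$ diffeomorphisms of $I$, equal to the identity
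outside $I_0$, with $g_j<f_j$ in the interior of $I_0$. The
\emph{size} of the lune is
$\|f_j-\id\|_{C^k}+\|g_j-\id\|_{C^k}$. If the size is small, replacing
the diagonal by either graph gives a curve $C^k$-close to $\cal C$,
which is therefore convex with positive curvature.

The \emph{marginals} of $\Lambda_j$ are the densities of the two
projections of $\nu|_{\Lambda_j}$:
$$X_j(u)=\int_{g_j(u)}^{f_j(u)}W_j(u,u')\,du',\qquad
Y_j(u')=\int_{f_j^{-1}(u')}^{g_j^{-1}(u')}W_j(u,u')\,du.\eqno(1.1)$$

\emph{Definition 1.1.} Lunes $\Lambda_1,\dots,\Lambda_N$ over $I_0$
form a \emph{closed chain} if $Y_j=X_{j+1}$ for all $j$ mod $N$. The
common value of the $\nu(\Lambda_j)$ is the \emph{mass} of the chain.

\emph{1.2 Special bands.} The bands of interest are those whose lines
all belong to the family being measured.

\emph{Example 1.1.} Let $N\geq 4$ be even, and let $0<p<N/2$ be prime
to $N$. Let $\cal C$ be the circle of radius $R=1/\cos(\pi p/N)$ about
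the origin. These radii are dense in $(1,\infty)$. With
$e(\theta)=(\cos\theta,\sin\theta)$ and $I$ short, the points
$B_j(u)=R\,e(u+(2j-1)\pi p/N)$ form a band. The line $\ell_j(u)$ is
tangent to the unit circle at $e(\theta_j(u))$, where
$\theta_j(u)=u+2\pi pj/N$.

\emph{Example 1.2.} The projective map
$$(x,y)\longmapsto\Big(\frac{x-y}{x+y+2},\ \frac1{x+y+2}\Big)$$
takes the unit circle to an ellipse $\cal C$ in the upper half-plane.
It takes horizontal lines to lines through $Q_+=(1,0)$, and vertical
lines to lines through $Q_-=(-1,0)$. The images of the rectangles with
vertices $(\pm\cos u,\pm\sin u)$, $0<u<\pi/2$, form a band of order
four, whose lines pass alternately through $Q_+$ and $Q_-$.

\emph{1.3 Non-degeneracy.} Call a band \emph{non-degenerate} if
$W_1(u,u)/W_N(u,u)$ has nowhere vanishing derivative.

\textbf{Proposition 1.1.} \emph{After an arbitrarily $C^\infty$-small
change of $\cal C$ within the arcs of a band, and after shrinking $I$,
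one obtains a non-degenerate band whose lines are all lines of the
original band.}

\emph{Proof.} If the ratio is not constant, shrink $I$. If it is
constant, take a diffeomorphism $\psi$ of $I$ close to the identity
and supported near a point $u_0$, with $\psi(u_0)=u_0$ and
$\psi'(u_0)\neq1$. Replace $\ell_1(u)$ by $\ell_1(\psi(u))$, and
redefine $B_1,B_2$ as the intersections of consecutive lines. This
changes $\cal C$ slightly. It replaces $W_1$ by
$W_1(u,\psi(u'))\psi'(u')$, and leaves $W_N$ unchanged since
$N\geq3$. The ratio has changed at $u_0$ but not far from $u_0$, so we
are in the first case.
\vspace{.4cm}

\textbf{2. The holonomy of a chain of lunes.}

\emph{2.1 Notation.} Fix a non-degenerate band and a compact interval
$I_0$, which we may take to be $[0,1]$. We send its endpoints to
infinity by setting
$$u=\frac1{1+e^{-s}},\qquad \omega(s)=\frac{du}{ds}=u(1-u),\qquad
\mu(s)=\epsilon\,\omega(s)^k .$$
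The function $\omega$ is comparable to $e^{-|s|}$, and all derivatives
of $\log\omega$ of positive order are bounded. The parameter
$\epsilon>0$ is small, and constants never depend on it. Until the end
of the proof of Proposition 4.1, maps and marginals are written in the
variable $s$. Then (1.1) holds with $W_j$ replaced by
$$V_j(s,s')=W_j(u(s),u(s'))\,\omega(s)\,\omega(s').$$
In a strip about the diagonal, $V_j/\omega(s)^2$ is bounded above and
below by positive constants, and has bounded derivatives. Put
$c_j(s)=1/W_j(u(s),u(s))$.

Denote by $\cS^a$ the class of smooth functions $\varphi$ on
$\mathbb R$, depending on $\epsilon$, such that
$|\varphi^{(l)}|\leq C_l\,\mu^a$ for every $l\geq0$. We have
$\cS^a\cS^b\subset\cS^{a+b}$. For small $\epsilon$ the maps in
$\id+\cS^1$ are diffeomorphisms, and this class is closed under
composition and inversion. Write
$f_*\alpha=(\alpha/f')\circ f^{-1}$ for the push-forward of a density.
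If $f\in\id+\cS^1$ and $\alpha\in\omega^2\cS^a$, Taylor's formula
gives
$$f_*\alpha-\alpha\in\omega^2\cS^{a+1},\qquad
\int_{f^{-1}(s)}^s\alpha-\alpha(s)(f(s)-s)\in\omega^2\cS^{a+2}.
\eqno(2.1)$$

\emph{2.2 Successive projection.} Let $m=\mu\omega^2$. Suppose
$g_j\in\id+\cS^1$ and $X_j\in m(1+\cS^1)$ are given. The first formula
in (1.1) determines $f_j$, and the second then determines $Y_j$. By
the implicit function theorem and Taylor's formula,
$$f_j-g_j\in\mu c_j(1+\cS^1),\qquad Y_j\in m(1+\cS^1).\eqno(2.2)$$
Given $\gamma\in\cS^1$, we take
$$g_1=\id+\gamma,\qquad g_2=\dots=g_N=\id,\qquad X_1=m,$$
and set successively $X_2=Y_1,\dots,X_N=Y_{N-1}$. All the conditions
for a closed chain now hold, except $Y_N=X_1$. Following
\cite{Freire}, we call the defect the \emph{holonomy}:
$$\hol[\gamma](s)=\int_{-\infty}^s(X_1-Y_N)
=\sum_{j=1}^N\int_{-\infty}^s(X_j-Y_j).$$
The function $X_1-Y_N$ lies in $\omega^2\cS^2$ by (2.2). Its integral
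is zero, since $X_j$ and $Y_j$ both have integral $\nu(\Lambda_j)$.
Integrating from the nearer end of $\mathbb R$, we find
$\hol[\gamma]\in\omega^2\cS^2$.

\textbf{Proposition 2.1.} \emph{For every integer $M\geq2$ there is
$\gamma\in\cS^1$ with $\hol[\gamma]\in\omega^2\cS^M$.}

\emph{Proof.} We claim that, for $\gamma\in\cS^1$ and
$\eta\in\cS^a$ with $a\geq1$,
$$\hol[\gamma+\eta]-\hol[\gamma]-m\eta\in\omega^2\cS^{a+2}.
\eqno(2.3)$$
Consider $\gamma+\tau\eta$ for $0\leq\tau\leq1$, and denote
$\partial/\partial\tau$ by a dot. The estimates below are uniform in
$\tau$. Put $\alpha_j=V_j(s,f_j)\dot f_j$ and
$\beta_j=V_j(s,g_j)\dot g_j$. Differentiating (1.1) gives
$$\dot X_j=\alpha_j-\beta_j,\qquad
\dot Y_j=(f_j)_*\alpha_j-(g_j)_*\beta_j,$$
and hence
$$\frac{\partial}{\partial\tau}\hol
=\sum_{j=1}^N\Big(\int_{f_j^{-1}(s)}^s\alpha_j
-\int_{g_j^{-1}(s)}^s\beta_j\Big).$$
Since $\dot X_1=0$, we have
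$\alpha_1=\beta_1=V_1(s,g_1)\eta\in\omega^2\cS^a$. Thus
$\dot Y_1\in\omega^2\cS^{a+1}$, by (2.1). For $j\geq2$ we have
$\beta_j=0$, and inductively
$\alpha_j=\dot Y_{j-1}\in\omega^2\cS^{a+1}$. The terms of the sum with
$j\geq2$ therefore lie in $\omega^2\cS^{a+2}$. Modulo this class, the
first term equals $\alpha_1\cdot(f_1-g_1)$ by (2.1), and hence equals
$m\eta$ by (2.2). Integration in $\tau$ proves (2.3).

If $\hol[\gamma]\in\omega^2\cS^{a+1}$, then $\eta=-\hol[\gamma]/m$
lies in $\cS^a$, and (2.3) gives
$\hol[\gamma+\eta]\in\omega^2\cS^{a+2}$. Start from $\gamma=0$, $a=1$,
and repeat this step $M-2$ times.
\vspace{.4cm}

\textbf{3. Deformations of two adjacent lunes.}

Let $r=k+1$, and take the chain given by Proposition 2.1 with $M=r+4$.
The remaining error is
$$E=X_1-Y_N\in\omega^2\cS^{r+4}.$$
We shall remove it by deforming $\Lambda_1$ and $\Lambda_N$, keeping
$Y_1$ and $X_N$ fixed.

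\emph{3.1 Basic construction.} In either of these two lunes, let $s$
be the parameter of the lines $\ell_0=\ell_N$, and let $\sigma$ be the
other coordinate. Write $V(\sigma,s)$ for the density. The lune has
the form $h^-(\sigma)\leq s\leq h^+(\sigma)$, where $(h^-,h^+)$ is
$(g_N,f_N)$ or $(f_1^{-1},g_1^{-1})$. Its \emph{zigzag map} is
$Z=h^+\circ(h^-)^{-1}$. A subscript $i\in\{1,N\}$ will specify the
lune when necessary. By (2.2),
$$Z_i=\id+v_i,\qquad v_i\in\mu c_i(1+\cS^1).\eqno(3.1)$$

Given $s$ and a number $b$ with $\xi=b/\omega(s)^2$ small, define
$\sigma$, $s^+$ and $b^+$, in this order, by
$$\int_\sigma^{(h^-)^{-1}(s)}V(\sigma',s)\,d\sigma'=b,\qquad
\int_{h^+(\sigma)}^{s^+}V(\sigma,s')\,ds'
=\int_{h^-(\sigma)}^{s}V(\sigma,s')\,ds',$$
$$b^+=\int_\sigma^{(h^+)^{-1}(s^+)}V(\sigma',s^+)\,d\sigma'.
\eqno(3.2)$$
By the implicit function theorem, $\sigma-s$, $s^+-s$ and
$b^+/\omega(s)^2$ are smooth functions of $(s,\xi)$, defined for
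$|\xi|$ less than a fixed constant, with uniformly bounded
derivatives. At $\xi=0$ we have $s^+=Z(s)$, $b^+=0$ and
$\partial b^+/\partial b=(h^-)'(\sigma)/(h^+)'(\sigma)$. So we may
write
$$s^+=\widehat Z(s,\xi),\quad b^+=\kappa(s,\xi)\,b,\qquad
\widehat Z(s,0)=Z(s),\quad \kappa(s,0)=1/Z'(s).\eqno(3.3)$$

Now let $b$ depend on $s$. With $D=\mu\,d/ds$, let $\cB$ be the set of
functions $b\in W^{r,\infty}_{loc}(\mathbb R)$ such that
$\xi=b/\omega^2$ satisfies
$$|D^l\xi|\leq\mu^{r+2},\qquad 0\leq l\leq r.$$
The set $\cB$ is convex, and compact for locally uniform convergence.
For $b\in\cB$, the ordinary derivatives of $\xi$ of orders $0,\dots,r$
are $O(\mu^2)$. As $s$ varies, the points $(\sigma,s)$ and
$(\sigma,s^+)$ therefore trace the graphs of two new maps
$\tilde h^-,\tilde h^+$, and
$$|(\tilde h^\pm-h^\pm)^{(l)}|\leq C\mu^2,\qquad 0\leq l\leq r.
\eqno(3.4)$$
In particular $\tilde h^-<\tilde h^+$. To $b\in\cB$ we associate a
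diffeomorphism $F$ and a \emph{linear} operator $U=U[b]$:
$$F(s)=\widehat Z(s,\xi(s)),\qquad
(U\beta)(F(s))=\kappa(s,\xi(s))\,\beta(s).$$
The second equation in (3.2) says that the new lune has the same
$\sigma$-marginal as the old one. The first and third say that its
$s$-marginal has changed by $U[b]b-b$. Hence, after deforming the two
lunes by $b_1,b_N\in\cB$, the error $X_1-Y_N$ becomes
$$E-(1-U_1)b_1+(1-U_N)b_N,\qquad U_i=U_i[b_i].\eqno(3.5)$$

\emph{3.2 Iterates of the zigzag maps.} All estimates in the rest of
this section are uniform in $b_1,b_N\in\cB$. By non-degeneracy we can
choose $s_0,s_1$, independent of $\epsilon$, so that
$$L_0:=\frac{(c_1/c_N)(s_0)}{(c_1/c_N)(s_1)}>1 .$$
Introduce the coordinates $t_i=\int_{s_0}^s ds/v_i$. We regard the
functions on which $U_i$ acts as densities, so that $\beta$ is
represented in the coordinate $t_i$ by $v_i\beta$. By (3.1), bounds on
derivatives with respect to $t_1$, $t_N$ or $D$ are equivalent.

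\textbf{Lemma 3.1.} \emph{In the coordinate $t_i$, uniformly in
$n\in\mathbb Z$, we have $(U_i^n\beta)\circ F_i^n=w_n\beta$, where}
$$\|w_n-1\|_{W^{r,\infty}}+\|(F_i^n)'-1\|_{W^{r-1,\infty}}
+\|F_i^n-Z_i^n\|_\infty\leq C\epsilon .$$

\emph{Proof.} We drop the index $i$. For $b=0$, the displacement and
the weight of one step in the coordinate $t$ are
$$\int_0^1\frac{v(s)\,d\tau}{v(s+\tau v(s))}\in1+\cS^1,\qquad
\frac{v(s+v(s))}{v(s)(1+v'(s))}\in1+\cS^2 .$$
A $t$-derivative of an element of $\cS^1$ lies in $\cS^2$. By (3.3), a
general $b\in\cB$ changes these two quantities, and their first $r$
derivatives in $t$, by $O(\mu^{r+1})$. Thus $F(t)=t+1+O(\mu)$.
Moreover $F-Z$, the derivatives of $F-\id$ of orders $1,\dots,r$, and
the derivatives of $w_1-1$ of orders $0,\dots,r$ are all $O(\mu^2)$.

Along any orbit of $F$,
$$\sum_{j\in\mathbb Z}\mu(F^jt)^2\leq C\int\mu^2\,dt
\leq C\int\mu\,ds\leq C\epsilon .$$
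For $n>0$ we have $\log(F^n)'=\sum_{j=0}^{n-1}\log F'\circ F^j$ and
$\log w_n=\sum_{j=0}^{n-1}\log w_1\circ F^j$. The first two estimates
follow by differentiating these sums, with induction on the order. The
third follows by telescoping, since all $Z^j$ have Lipschitz constant
$1+O(\epsilon)$. The case $n<0$ follows by inversion.

\emph{3.3 The linear equation.} In this subsection $t=t_1$, and
$\|\cdot\|$ is the $W^{r,\infty}$ norm of a density written in this
coordinate. Fix a smooth function $\chi(t)$, supported in $[-1,1]$,
whose integer translates $\chi_n=\chi(\cdot-n)$ have sum $1$. Then
$\int\chi\,dt=1$. We also write $\chi$ for the density $\chi\,dt$.

\textbf{Proposition 3.2.} \emph{For small $\epsilon$ and all
$b_1,b_N\in\cB$ there are densities $\beta_1,\beta_N$ and a number
$\lambda$ such that
$$E=(1-U_1)\beta_1+(1-U_N)\beta_N+\lambda\chi.\eqno(3.6)$$
Written in the variable $s$, they satisfy
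$|D^l(\beta_i/\omega^2)|\leq C\mu^{r+3}$ for $0\leq l\leq r$. They
depend continuously on $(b_1,b_N)$ for locally uniform convergence.}

\emph{Proof.} We repeatedly use the identities
$$1-U^n=(1-U)\sum_{j=0}^{n-1}U^j,\qquad
1-U^{-n}=-(1-U)\sum_{j=1}^nU^{-j}.\eqno(3.7)$$
If a density $G$ is supported in a $t$-interval of bounded length, the
supports of its iterates $U^jG$ have bounded overlap. By Lemma 3.1,
the sums in (3.7), applied to $G$, then have norm at most $C\|G\|$,
independently of $n$.

(1) \emph{Rolling up.} For $n\in\mathbb Z$, let $j(n)$ be an integer
$j$ minimizing $|Z_1^{-j}(n)|$. It does not depend on $b_1$. For $n$
in a bounded range and $\epsilon$ small, $j(n)=n$. Set
$$SG=\sum_{n\in\mathbb Z}U_1^{-j(n)}(\chi_nG).$$
By Lemma 3.1, each term is supported in $J=[-2,2]$. Applying (3.7) to
each piece gives $G-SG=(1-U_1)\beta$. The contribution of $\chi_nG$ to
$\beta$ has norm at most $C\|\chi_nG\|$, and is supported within
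distance $2$ of the interval between $0$ and $n$.

Take $G=E$. Then $\|\chi_nE\|$ is at most $C\omega^2\mu^{r+5}$,
evaluated at $t=n$. At a point $s\leq s_0$, the density $\beta$ and
its first $r$ derivatives, in the coordinate $t$, are thus bounded by
$$C\int_{-\infty}^s\omega^2\mu^{r+4}\,ds
\leq C\,\omega(s)^2\mu(s)^{r+4}.$$
The same bound holds for $s\geq s_0$, on integrating from $+\infty$.
Division by $v_1$ gives the bound required in the variable $s$. Also
$\|SE\|\leq C\epsilon^{r+4}$.

It remains to solve (3.6) with $E$ replaced by a density $G$ supported
in $J$. It is enough to find solutions of norm at most $C\|G\|$,
supported in a fixed compact $s$-interval.

(2) \emph{Stretching.} Choose integers $n_N,n_1$ so that $Z_N^{n_N}$
takes $s_0$ to within one step of $s_1$, and $Z_1^{-n_1}$ takes the
resulting point back to within one step of $s_0$. The derivative of
the change of coordinates is
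$$dt_N/dt_1=v_1/v_N=c_1/c_N+O(\epsilon),$$
and its higher derivatives in $t_1$ are $O(\epsilon)$. In the
composition $F_1^{-n_1}F_N^{n_N}$ we pass from $t_1$ to $t_N$ near
$s_0$, and from $t_N$ to $t_1$ near $s_1$. By Lemma 3.1, on bounded
$t$-intervals this composition is therefore $O(\epsilon)$-close in
$W^{r,\infty}$ to an affine map with slope $L_0$ and bounded constant
term. The weight of $U_1^{-n_1}U_N^{n_N}$ is $O(\epsilon)$-close to
$1/L_0$ in the same sense.

For a fixed integer $q$, put
$$T=(U_1^{-n_1}U_N^{n_N})^q,\qquad L=L_0^q .$$
If $G$ is supported in $J$, then $TG$ is supported in an interval of
length at most $5L$, within distance $C_q$ of the origin. Rolling it
up, we obtain, for some number $t_*$,
$$(STG)(t)=\sum_n\Big(\frac{\chi(t)}L+O(\epsilon)\Big)\,
G\Big(\frac{t+n-t_*}L+O(\epsilon)\Big).\eqno(3.8)$$
There are at most $CL$ non-zero terms. Each $O(\epsilon)$ stands for a
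function of $t$ with $W^{r,\infty}(J)$ norm at most $C_q\epsilon$. By
(3.7), applied to the $2q$ factors of $T$ and then to $S$,
$$G-STG=(1-U_1)\beta_1+(1-U_N)\beta_N,\qquad
\|\beta_i\|\leq C_q\|G\|.\eqno(3.9)$$
These $\beta_i$ are supported in a fixed compact $s$-interval
containing $s_0$ and $s_1$.

(3) \emph{Contraction.} Let $AG=STG-(\int G\,dt)\chi$, which is again
supported in $J$. Differentiate (3.8) $l$ times, where
$0\leq l\leq r$. Each derivative falling on $G$ gains a factor $1/L$,
up to $O(\epsilon)$. So the terms containing a derivative of $G$
contribute at most $(C/L+C_q\epsilon)\|G\|$, with $C$ independent of
$q$. Up to an error $C_q\epsilon\|G\|$, the remaining terms add up to
$$\chi^{(l)}(t)\cdot\frac1L\sum_nG\Big(\frac{t+n-t_*}L\Big).$$
This Riemann sum differs from $\int G\,dt$ by at most $C\|G\|/L$.
Hence
$$\|AG\|\leq(C/L+C_q\epsilon)\|G\|.$$
Choose $q$ large, and then $\epsilon$ small, so that $\|A\|\leq1/2$.
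The density $G_*=\sum_{n\geq0}A^nG$ satisfies $\|G_*\|\leq2\|G\|$ and
$$G=G_*-AG_*=(G_*-STG_*)+\Big(\int G_*\,dt\Big)\chi .$$
Now (3.9), applied to $G_*$, gives the required solution.

Finally, for fixed $\epsilon$, the integers $j(n),n_1,n_N,q$ do not
depend on $(b_1,b_N)$. Each term of each series above is obtained from
$E$ by finitely many compositions, multiplications and integrations,
so it depends continuously on $(b_1,b_N)$. The series converge
uniformly, with bounds independent of $(b_1,b_N)$. This proves the
continuity.
\vspace{.4cm}

\textbf{4. Existence of closed chains.}

\textbf{Proposition 4.1.} \emph{Given a non-degenerate band and a
compact interval $I_0\subset I$, there are closed chains of lunes over
$I_0$ of every sufficiently small mass. Their sizes tend to zero with
the mass.}

\emph{Proof.} For small $\epsilon$ we have
$C\mu^{r+3}\leq\mu^{r+2}$. So Proposition 3.2 defines a continuous map
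$$(b_1,b_N)\longmapsto(\beta_1,-\beta_N)$$
of the compact convex set $\cB\times\cB$ into itself. By the
Schauder--Tychonoff theorem it has a fixed point. Deform $\Lambda_1$
and $\Lambda_N$ accordingly. The equations $Y_j=X_{j+1}$ still hold
for $1\leq j<N$, and (3.5) and (3.6) give $X_1-Y_N=\lambda\chi$. The
first $N-1$ equations imply that all the lunes have the same measure,
so $\int X_1=\int Y_N$. Hence $\lambda=0$, and the chain is closed.

Since $Y_1$ was not changed, the mass is
$\int m\,ds=\epsilon\int\omega^{k+2}ds$. By (2.2) and (3.4), the maps
$f_j,g_j$ are $C^k$ in $s$, and differ from the identity by $O(\mu)$
together with their first $k$ derivatives. Returning to the variable
$u$, with $d/du=\omega^{-1}d/ds$, we get
$$\Big|\frac{d^l}{du^l}(f_j(u)-u)\Big|\leq C\epsilon\,(u(1-u))^{k+1-l},
\qquad 0\leq l\leq k,$$
and likewise for $g_j$. So these maps extend by the identity to $C^k$
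diffeomorphisms of $I$, and the lunes have size $O(\epsilon)$.

Different chains can be placed side by side. Take disjoint compact
intervals $I_1,I_2,\dots$ converging to a point of $I$. Over $I_a$
take a closed chain with lunes of size at most $2^{-a}\delta$, where
$\delta$ is small. We may give the chains numbered $2a-1$ and $2a$ the
same mass. Each lune has an inner and an outer arc, relative to the
domain bounded by $\cal C$. Any choice of one arc from each lune gives
a $C^k$ curve within $O(\delta)$ of $\cal C$. Letting $K_0$ be the
body defined by all the inner arcs, we have proved the following.

\textbf{Corollary 4.2.} \emph{Let $\cal C$ carry a non-degenerate
band, and let a $C^k$ neighborhood of $\cal C$ be given. There are a
convex body $K_0$ and a sequence of disjoint closed chains of lunes,
attached to the outside of $K_0$, with the following property. The
union of $K_0$ with any collection of the lunes is a convex body whose
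boundary has positive curvature and lies in the given neighborhood.
The chains may be taken to come in pairs of equal mass.}
\vspace{.4cm}

\textbf{5. Examples of non-uniqueness.}

In each example we choose a band and a measure $\nu$, and apply
Proposition 1.1 and Corollary 4.2. We then make one of two choices for
each chain (or pair of chains), and check that the data do not depend
on the choice. The choices are independent, so they produce
uncountably many different bodies.

\emph{5.1 Chords tangent to a circle.} Use Example 1.1 and the measure
$d\nu=(|z|^2-1)^{-1/2}dA$, where $dA$ denotes area. In the coordinates
$z=e(\theta)+\rho\,e'(\theta)$ we have $dA=|\rho|\,d\rho\,d\theta$ and
$\rho^2=|z|^2-1$. Thus $d\nu=d\rho\,d\theta$, and $\rho$ is arc length
along the tangent line. It follows that $Y_j(u)$ and $X_{j+1}(u)$ are
the lengths of $\ell_j(u)\cap\Lambda_j$ and
$\ell_j(u)\cap\Lambda_{j+1}$, multiplied by the same factor
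$\theta_j'(u)>0$. In a closed chain these two lengths are equal.

Exactly two tangent lines pass through each point of a lune, namely
the two coordinate lines. So a tangent line which meets a lune is one
of the $\ell_j(u)$. It meets only the lunes $\Lambda_j$ and
$\Lambda_{j+1}$ of a single chain. Since $N$ is even, one of these has
even index and the other has odd index. From each chain, add to $K_0$
either all the even lunes or all the odd lunes. The lengths of the
tangent chords do not depend on these choices. As the radii in
Example 1.1 are dense, we obtain:

\textbf{Proposition 5.1.} \emph{Let $R>1$. Every $C^k$ neighborhood of
the disk of radius $R$ about the origin contains uncountably many
convex bodies which cut chords of the same length on each tangent line
of the unit circle.}

\emph{5.2 Point sources.} Use Example 1.2 and the measure
$d\nu=y^{q-2}dA$, where $q\geq1$ is an integer. In polar coordinates
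centered at either $Q_+$ or $Q_-$,
$$d\nu=(\sin\theta)^{q-2}\,\rho^{q-1}\,d\rho\,d\theta .$$
The equation $Y_j=X_{j+1}$ now says that $\int\rho^{q-1}d\rho$ has the
same value over $\ell_j(u)\cap\Lambda_j$ as over
$\ell_j(u)\cap\Lambda_{j+1}$. Again exactly two of the measured lines
pass through each point of a lune. Choosing even or odd lunes as
before, we get uncountably many bodies $K$ in the upper half-plane for
which
$$\int_0^\infty 1_K(Q_\pm+\rho\,e(\theta))\,\rho^{q-1}\,d\rho
\eqno(5.1)$$
is independent of $K$, for both sources and every $\theta$. For $q=1$
this is the directed X-ray. Any two points can be moved to $Q_\pm$ by
a similarity, so we have:

\textbf{Proposition 5.2.} \emph{For any two points of the plane there
are uncountably many convex bodies, with $C^k$ boundaries of positive
curvature, which have the same directed X-rays at both points.}

\textbf{Corollary 5.3.} \emph{Let $1\leq q<n$, and let two points of
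$\mathbb R^n$ be given. There are uncountably many convex bodies such
that each $q$-plane through either point cuts all of them in sections
of the same $q$-volume. For $q=1$ the bodies have the same directed
X-rays at both points.}

\emph{Proof.} For the planar bodies $K$ above, consider the convex
bodies
$$\{(x,y,z)\in\mathbb R^2\times\mathbb R^{n-2}:\ (x,y)\in K,\ |z|\leq y\}.$$
A ray from $(\pm1,0,0)$ either lies in the wedge $|z|\leq y$ or misses
all these bodies. In the first case, its integral of
$\rho^{q-1}d\rho$ over the body equals (5.1) for the projected ray,
times a factor depending only on the ray. Now use polar coordinates in
the $q$-plane.

\emph{5.3 Caps.} Return to Example 1.1, with any measure $\nu$, and
let
$$H_\theta=\{z:\langle z,e(\theta)\rangle\geq1\}.$$
We continue to write $\theta_j(u)$ for the angle of tangency of
$\ell_j(u)$, with $\theta_N=\theta_0+2\pi p$. The point $(u,u')$ of
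$\Lambda_j$ lies in $H_\theta$ exactly when
$\theta\in[\theta_{j-1}(u),\theta_j(u')]$ mod $2\pi$. Hence the
derivative of $\theta\mapsto\nu(\Lambda_j\cap H_\theta)$ on the circle
is $(\theta_{j-1})_*X_j-(\theta_j)_*Y_j$, and its integral is
$\int\theta_jY_j-\int\theta_{j-1}X_j$. For a closed chain the
derivatives add up to zero, and the integrals add up to $2\pi p$ times
the mass. Therefore
$$\sum_{j=1}^N\nu(\Lambda_j\cap H_\theta)=p\,\nu(\Lambda_1)
\qquad\mbox{for every }\theta.\eqno(5.2)$$
Take $\nu$ to be area. From each pair of chains of equal mass, add to
$K_0$ all the lunes of exactly one chain. By (5.2), the areas of the
caps do not depend on the choices.

\textbf{Proposition 5.4.} \emph{Let $R>1$. Every $C^k$ neighborhood of
the disk of radius $R$ about the origin contains uncountably many
convex bodies from which each tangent line of the unit circle cuts off
caps of the same area.}

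\emph{5.4 Dimension four.} Let
$K=\{(x,y):x_-\leq x\leq x_+,\ |y|\leq\varphi(x)\}$ be a planar convex
body symmetric about the $x$-axis. It generates the convex body of
revolution
$$\widehat K=\{(x,z)\in\mathbb R\times\mathbb R^3:(x,|z|)\in K\}.$$
Up to a rotation about the axis, a hyperplane tangent to the unit
sphere has the equation $x\cos\theta+z_1\sin\theta=1$, with
$0\leq\theta\leq\pi$. For $0<\theta<\pi$, put
$l(x)=(1-x\cos\theta)/\sin\theta$. The volume of the section is
$$\frac\pi{\sin\theta}\int_{x_-}^{x_+}\big(\varphi(x)^2-l(x)^2\big)_+\,dx
=\frac{2\pi}{\sin\theta}\int_{K\cap H_\theta}y\,dA,\eqno(5.3)$$
as one sees by integrating first in $y$ on the right.

In Example 1.1, choose $I$ so that the arcs of the band and their
mirror images in the $x$-axis have pairwise disjoint closures. In
particular the arcs avoid the axis, and we can use $d\nu=|y|\,dA$.
Every change made to an arc is copied onto its mirror image, so that
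all the bodies remain symmetric.

For a given closed chain, let $A^+(\theta)$ and $A^-(\theta)$ be the
parts of the sum (5.2) coming from the lunes above and below the axis.
If we add to $K_0$ the lunes above the axis, with their mirror images,
the integral on the right of (5.3) increases by
$A^+(\theta)-A^+(-\theta)$. If instead we add the lunes below the
axis, with their mirror images, it increases by
$A^-(-\theta)-A^-(\theta)$. These two amounts are equal, because
$A^++A^-$ is constant.

Make one of these two choices for each chain. The volumes (5.3) do not
depend on the choices, and by continuity the same is true for
$\theta=0$ and $\theta=\pi$. The bodies $\widehat K$ coincide with the
ball near the axis, so they are $C^k$-close to it. This proves our
last result.

\textbf{Proposition 5.5.} \emph{Let $R>1$. Every $C^k$ neighborhood of
the ball of radius $R$ about the origin in $\mathbb R^4$ contains
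uncountably many convex bodies of revolution such that each hyperplane
tangent to the unit sphere cuts all of them in sections of the same
volume.}

\end{document}
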